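\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[margin=2.2cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rmk}{Remark}
\newcommand{\scal}{\mathrm{scal}}

\title{The classification of $SU(2)$-invariant steady gradient Ricci solitons on four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
By means of a comparison principle for the soliton equations, we classify the complete, simply connected, four-dimensional steady gradient Ricci solitons on which a compact Lie group acts with cohomogeneity one. No assumption is made on curvature, collapsing or asymptotics. We show that the $SU(2)$-invariant solitons which are not $U(2)$-invariant form a single arc on the line bundle $\mathcal{O}(-4)$, and that this arc joins the Atiyah--Hitchin metric to Appleton's non-collapsed soliton.
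\end{abstract}

\section{Introduction}
A \textit{steady gradient Ricci soliton} is a Riemannian manifold $(M,g)$ which carries a function $u$ with
\begin{align}\label{soliton}
\mathrm{Ric}(g)+\mathrm{Hess}(u)=0.
\end{align}
Complete solutions of \eqref{soliton} give eternal Ricci flows, and are natural models for Type II singularities. We count Ricci-flat metrics among them. Many of the known examples, beginning with the Bryant soliton, have \textit{cohomogeneity one}: a compact group of isometries has orbits of codimension one, so that \eqref{soliton} becomes a system of ordinary differential equations.

In dimension four, most of these examples live on the total spaces $M_n$ of the line bundles $\mathcal{O}(-n)\to\mathbb{S}^2$. The group $SU(2)$ acts on $M_n$ with principal orbit $\mathbb{S}^3/\mathbb{Z}_n$, and the zero section is a singular orbit, called the \textit{bolt}. A complete $SU(2)$-invariant soliton on $M_n$ has a scale-invariant parameter $\kappa\ge0$, defined by
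\begin{align*}
4\pi\kappa^2=(\text{area of the bolt})\cdot(\text{scalar curvature of $g$ at the bolt}).
\end{align*}
Solitons which are invariant under the larger group $U(2)$ were constructed by Stolarski \cite{Stolarski}, Wink \cite{Wink} and Appleton \cite{Appleton}, and Appleton found a non-collapsed one for each $n\ge3$. We write $\kappa_n>0$ for its parameter, and set $\kappa_1=\kappa_2=0$. The uniqueness of Appleton's soliton was proved recently by Ribeiro--Tran \cite{RT}, Deng--Wang \cite{DW} and Law \cite{Law}. The first two of these papers also determine which $U(2)$-invariant solutions are complete.

Much less is known without the extra circle symmetry. By perturbing Appleton's soliton on $M_4$, Buttsworth \cite{Buttsworth} produced complete solitons that are $SU(2)$-invariant but not $U(2)$-invariant. His degree argument gives at least one soliton for each sufficiently small value of a symmetry-breaking parameter. Deng and Wang \cite{DW} showed that a \textit{non-collapsed}, non-Ricci-flat cohomogeneity one steady soliton in dimension four is covered by the Bryant soliton or by one of Appleton's, so Buttsworth's examples are collapsed. These results leave open how far his family extends, whether its members are unique, and whether there are similar solitons on $M_1$, $M_2$ or $\mathbb{R}^4$. We answer all three questions.

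\begin{thm}\label{main}
Up to scaling and isometry, the complete $SU(2)$-invariant steady gradient Ricci solitons on $M_4$ that are not $U(2)$-invariant form one continuous family $g_\kappa$, with exactly one member for each $\kappa\in[0,\kappa_4)$ and none for $\kappa\ge\kappa_4$. The metric $g_0$ is the Atiyah--Hitchin metric, and $g_\kappa$ converges to Appleton's soliton as $\kappa\to\kappa_4$. On $\mathbb{R}^4$, and on $M_n$ for $n\neq4$, every complete $SU(2)$-invariant steady gradient Ricci soliton is $U(2)$-invariant.
\end{thm}
Continuity and convergence are meant in the $C^\infty$ sense on compact sets away from the bolt, whose area is held fixed. We also describe the ends of these solitons (Proposition \ref{asymptotics}). For $\kappa>0$, two directions grow like the square root of the distance, while the third converges to a circle of finite length. With the normalisation $\scal+|\nabla u|^2=1$, every length occurs.

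Theorem \ref{main} allows us to remove the non-collapsing hypothesis from the four-dimensional classification in \cite{DW}, and to include the Ricci-flat case.
\begin{thm}\label{classification}
Let $(M^4,g)$ be a complete, non-compact and simply connected steady gradient Ricci soliton on which a compact Lie group acts isometrically with cohomogeneity one. Up to scaling and isometry, $g$ is one of the following:
\begin{enumerate}
\item the flat metric on $\mathbb{R}^4$, or a member of the arc of $U(2)$-invariant solitons on $\mathbb{R}^4$ which joins the Taub-NUT metric to the Bryant soliton;
\item a member of the one-parameter family of $SO(3)\times SO(2)$-invariant solitons on $\mathbb{S}^2\times\mathbb{R}^2$ which starts at the Riemannian Schwarzschild metric;
\item the $U(2)$-invariant soliton on $M_n$ with parameter $\kappa$, for some $n\ge1$ and $\kappa\ge\kappa_n$;
\item the soliton $g_\kappa$ on $M_4$, for some $\kappa\in[0,\kappa_4)$.
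\end{enumerate}
The Ricci-flat metrics on this list are the flat, Taub-NUT, Schwarzschild, Taub-Bolt, Eguchi--Hanson and Atiyah--Hitchin metrics.
\end{thm}
The first three families are known \cite{Appleton,Ivey,RT,Stolarski,Wink}, and are described precisely in Section \ref{biaxial}. What is new is the determination of the fourth family, and the fact that there is nothing else.

Our method is not perturbative. We find variables in which the full $SU(2)$-invariant equations form a \textit{cooperative} system, so that ordered initial data at the bolt give ordered solutions. A shooting argument then yields existence and uniqueness together. The ratio of two warping functions serves as the independent variable, as it does in the $U(2)$-invariant uniqueness proofs of \cite{DW,Law}. The main point is a choice of dependent variables for which monotonicity survives the loss of symmetry.

\section{Preliminaries}
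In this section we recall the form of an $SU(2)$-invariant soliton, and establish some criteria for completeness.

\subsection{The metrics and their smoothness conditions}
We have $M_n=SU(2)\times_{U(1)}\mathbb{R}^2$, where $U(1)$ acts on $\mathbb{R}^2$ with weight $n$. On $\mathbb{R}^4=\mathbb{C}^2$ we use the standard action of $SU(2)$. Since \eqref{soliton} is affine in $u$, averaging allows us to assume that the potential of an invariant soliton is invariant. It is then a smooth even function of the distance $r$ from the singular orbit, and we take $u(0)=0$.

By \cite[Proposition 2]{Buttsworth}, an invariant soliton can be written on the principal part of the manifold as
\begin{align}\label{metric}
g=dr^2+f_1(r)^2\omega_1^2+f_2(r)^2\omega_2^2+f_3(r)^2\omega_3^2,
\end{align}
where the $\omega_i$ are dual to a fixed basis of $\mathfrak{su}(2)$ with $[X_1,X_2]=X_3$, $[X_2,X_3]=X_1$ and $[X_3,X_1]=X_2$. We say that $g$ is \textit{$U(2)$-invariant} if two of the $f_i$ coincide identically. On $M_n$ we can take $X_1$ to generate $U(1)$. Then $g$ is smooth at the bolt exactly when
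\begin{align}\label{smooth}
f_1^2=\frac{n^2r^2}{4}+r^4\phi_1(r^2),\qquad f_2^2=\phi_2(r^2)+r^{4/n}\phi_3(r^2),\qquad f_3^2=\phi_2(r^2)-r^{4/n}\phi_3(r^2)
\end{align}
for smooth functions $\phi_i$, where $\phi_2(0)>0$, and $\phi_3\equiv0$ unless $n\in\{1,2,4\}$; see \cite{VZ} and \cite[Theorems 2 and 3]{Buttsworth}. On $\mathbb{R}^4$ the condition is $f_i^2=r^2/4+r^4\phi_i(r^2)$ for each $i$. In all cases the $f_i$ are smooth functions of $r$ up to $r=0$.

\subsection{The soliton equations}
Throughout, $\{i,j,k\}=\{1,2,3\}$. Put
\begin{align*}
L_i=\frac{f_i'}{f_i},\qquad v=-u',\qquad \xi=L_1+L_2+L_3+v,\qquad R_i=\frac{f_i}{f_jf_k},\qquad \rho_i=\frac{R_i^2-(R_j-R_k)^2}{2}.
\end{align*}
The $\rho_i$ are the Ricci eigenvalues of the orbits, and \eqref{soliton} is equivalent to
\begin{align}\label{ode}
\xi'=-L_1^2-L_2^2-L_3^2,\qquad L_i'+\xi L_i=\rho_i
\end{align}
(see \cite[Section 3]{Buttsworth}). By a \textit{solution} we mean a solution of \eqref{ode} on a maximal interval $(0,r_{\max})$ which is smooth at the singular orbit. It is complete if and only if $r_{\max}=\infty$.

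The quantity $\scal+|\nabla u|^2$ is constant on any steady soliton, and $\scal\ge0$ on a complete one \cite[Corollary 2.5]{Chen}. We therefore consider only solutions for which this constant is non-negative, and we write it as $\kappa^2$ with $\kappa\ge0$. This agrees with the introduction when the bolt has area $4\pi$, that is, when $f_2(0)=1$. Since $\scal=-\Delta u$, we have
\begin{align}\label{conservation}
v'+\xi v=\kappa^2.
\end{align}

Now let
\begin{align*}
W=e^{-u}f_1f_2f_3,\qquad A_i=e^{-u}f_i^2=WR_i,\qquad dt=\frac{dr}{W},
\end{align*}
and denote $d/dt$ by a dot. This is the weighted version of the harmonic time used in Bianchi cosmology. As $W'=\xi W$, equations \eqref{ode} and \eqref{conservation} give
\begin{align}\label{toda}
\frac{d^2}{dt^2}\log f_i=W^2\rho_i=\frac{A_i^2-(A_j-A_k)^2}{2},\qquad \ddot u=-\kappa^2W^2.
\end{align}
Adding and subtracting these equations, we obtain
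\begin{align}\label{ratio}
W^2(\rho_i+\rho_j)=A_k(A_i+A_j-A_k),\qquad \frac{d^2}{dt^2}\log\frac{A_i}{A_j}=2(A_i-A_j)(A_i+A_j-A_k).
\end{align}
Thus $x=\log(A_i/A_j)$ solves a linear equation $\ddot x=Vx$, in which $V$ has the sign of $A_i+A_j-A_k$. In particular, $x$ and $\dot x$ have no common zero unless $x\equiv0$. Maximum principles for these ratios are also used in \cite{Appleton,DW,DWshrinking}.

\begin{lem}\label{sign}
Let $x=\log(A_2/A_3)$ on $M_n$, or let $x$ be any of the functions $\log(A_i/A_j)$ on $\mathbb{R}^4$. Then either $x\equiv0$, or $x\dot x>0$ for all small $r>0$.
\end{lem}
\begin{proof}
In these cases $V>0$ near $r=0$, and $x\dot x\to0$ as $r\to0$. The $t$-derivative of $x\dot x$ is $\dot x^2+Vx^2$.
\end{proof}

\subsection{Completeness}
The first part of the next lemma is contained in \cite[Proposition 3]{Buttsworth}.
\begin{lem}\label{extend}
A solution with $\xi>0$ on $(0,r_{\max})$ is complete. In particular, a solution with $f_1\le f_2=f_3$ on $(0,r_{\max})$ is complete.
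\end{lem}
\begin{proof}
Suppose that $\xi>0$ and $r_{\max}<\infty$. By \eqref{ode}, $\xi$ is bounded and the $L_i$ are square integrable near $r_{\max}$. Hence $\log f_i$ and $\rho_i$ are bounded there, and the linear equation for $L_i$ shows that $L_i$ is bounded as well. This contradicts maximality. If $f_1\le f_2=f_3$, then all $\rho_i$ are positive, so $(W\xi)'=W(\rho_1+\rho_2+\rho_3+\kappa^2)>0$ and $\xi$ stays positive.
\end{proof}

\begin{lem}\label{complete}
A complete solution has the following properties:
\begin{enumerate}
\item[(a)] $0\le v\le\kappa\le\xi$;
\item[(b)] $\liminf_{r\to\infty}\rho_i\le0$ for each $i$;
\item[(c)] $\int\max_iA_i^2\,dt$ diverges as $r\to\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) is standard (cf.\ \cite{BDW}). We have $v\ge0$ because $(Wv)'=\kappa^2W$, and $v\le\kappa$ because $\scal\ge0$. If $\kappa>0$ and the non-increasing function $\xi$ fell below $\kappa$, then \eqref{conservation} would give a positive lower bound for $v'$ from that point on, which is impossible. If $\kappa=0$, then $v=0$ and $\xi'\le-\xi^2/3$, so a negative value of $\xi$ would lead to blow-up.

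By (a) and \eqref{ode}, $\xi$ is bounded and the $L_i$ are square integrable on $[1,\infty)$. The Cauchy--Schwarz inequality then gives $L_i(r)=\int_1^r\rho_i+O(\sqrt r)$. If (b) failed, we would have $L_i\to\infty$, a contradiction.

Finally, $u\le0$, so $\max_iA_i^2\ge W^{4/3}$ and $\max_iA_i^2\,dt\ge W^{1/3}dr$. Since $W$ is non-decreasing, (c) follows.
\end{proof}

All of our incompleteness statements come from the following proposition.
\begin{prop}\label{runaway}
Suppose that $f_i>\max\{f_j,f_k\}$ and $L_i>\max\{L_j,L_k\}$ at some $r_0$. Then these inequalities hold on $[r_0,r_{\max})$, and the solution is incomplete.
\end{prop}
\begin{proof}
Let $x$ be either $\log(A_i/A_j)$ or $\log(A_i/A_k)$. By \eqref{ratio}, both functions are convex in $t$ for as long as $A_i$ is the largest of the three, so the inequalities persist. Moreover, there is a $\delta>0$ with $A_j,A_k\le(1-\delta)A_i$ for $r\ge r_0$. It follows that
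\begin{align*}
\ddot x\ge2\delta^2A_i^2\ge4\delta^2\frac{d^2}{dt^2}\log f_i,\qquad \rho_i\ge\frac{\delta}{2}R_i^2\ge\frac{\delta}{2f_i^2}.
\end{align*}
As $\dot x>0$ at $r_0$, the first estimate shows that $\log f_i-Cx$ is non-increasing for a large constant $C$.

Suppose that the solution is complete. The second estimate and Lemma \ref{complete}(b) show that $f_i$ is unbounded, so both choices of $x$ tend to infinity. Therefore
\begin{align*}
\frac{d^2}{dt^2}\log R_i=W^2(\rho_i-\rho_j-\rho_k)=\left(\frac32+o(1)\right)A_i^2 .
\end{align*}
By Lemma \ref{complete}(c), $R_i$ is eventually increasing. Then $\rho_i$ has a positive lower bound, which contradicts Lemma \ref{complete}(b).
\end{proof}

\section{The initial value problem}\label{ivp}
In this section we work on $M_n$. We scale so that $f_2(0)=f_3(0)=1$. Replacing $(X_2,X_3)$ by $(X_3,-X_2)$ exchanges $f_2$ and $f_3$. By Lemma \ref{sign}, we may therefore assume that either $f_2\equiv f_3$, or $f_2>f_3$ and $L_2>L_3$ for small $r>0$. All solutions on $M_n$ are normalised in this way from now on. For $n=4$ we put
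\begin{align*}
\gamma=f_2'(0)=-f_3'(0)\ge0 .
\end{align*}
We use the following short-time existence result. It is obtained from \cite[Theorems 4 and 5]{Buttsworth} by rescaling, the parameters there being $\alpha=\kappa^2/2$, $\beta=n/2$ and $\gamma$. For the $U(2)$-invariant case see also \cite[Theorem 2.1]{Appleton}.
\begin{thm}\label{shorttime}
For each $n\ge1$ and $\kappa\ge0$ there is a $U(2)$-invariant solution $S_n(\kappa)$ on $M_n$ with parameter $\kappa$. For each $\kappa,\gamma\ge0$ there is a solution $S(\kappa,\gamma)$ on $M_4$ with parameters $\kappa$ and $\gamma$, and $S(\kappa,0)=S_4(\kappa)$. These solutions depend continuously on the parameters, in the $C^\infty$ sense on compact subsets of $(0,r_{\max})$.
\end{thm}

We now introduce our main change of variables:
\begin{align*}
z=\log\frac{A_1}{A_2},\qquad q=e^z,\qquad m=\log(A_2A_3),\qquad y=\log\frac{A_2}{A_3},\qquad \psi=m+2\log f_2 .
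\end{align*}
Then $A_2^2=e^{m+y}$, $A_3^2=e^{m-y}$ and $W^2=qe^\psi$. Substituting into \eqref{toda} and \eqref{ratio} gives
\begin{align}\label{system}
\ddot z=-F,\qquad \ddot m=\Phi_1,\qquad \ddot y=\Phi_2,\qquad \ddot\psi=\Phi_3,
\end{align}
where
\begin{align}\label{forces}
\begin{split}
F&=2e^m(1-q)\big((1+q)e^y-1\big),\\
\Phi_1&=2qe^m\big((1-q)e^y+1\big)+2\kappa^2qe^\psi,\\
\Phi_2&=2e^m\big((1-q)e^y+q-e^{-y}\big),\\
\Phi_3&=\Phi_1+e^m\big((1-q^2)e^y+2q-e^{-y}\big).
\end{split}
\end{align}
The reason for this choice is visible in \eqref{forces}: \textit{for $0<q<1$ and $y\ge0$, all four functions are non-negative, and non-decreasing in each of $m,y,\psi$ and $\kappa$.} In the same range we have
\begin{align}\label{Flower}
F\ge2q(1-q)e^{m+y}>0.
\end{align}
The conditions \eqref{smooth} imply that, as $r\to0$,
\begin{align}\label{initial}
\sqrt q\sim\frac{nr}{2},\qquad \dot z=n+O(\sqrt q),\qquad m,\,y,\,\psi,\,\dot m,\,\dot y,\,\dot\psi=O(\sqrt q).
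\end{align}
If $n=4$, then in addition
\begin{align}\label{initialy}
y/\sqrt q\to2\gamma,\qquad \dot y/\sqrt q\to4\gamma .
\end{align}

Let $(0,r_*)$ be the largest interval on which $z<0$ and $\dot z>0$. By our normalisation and \eqref{system}, the functions $m,y,\psi,\dot m,\dot y,\dot\psi$ are non-negative and non-decreasing for as long as $z<0$. Unless the solution is $U(2)$-invariant, $y$ and $\dot y$ are strictly positive there. Exactly one of the following occurs:
\begin{itemize}
\item $r_*<r_{\max}$ and $z(r_*)=0$, in which case we say that the solution \textit{overshoots};
\item $r_*<r_{\max}$, $z(r_*)<0$ and $\dot z(r_*)=0$, in which case it \textit{undershoots};
\item $r_*=r_{\max}$, in which case it is \textit{critical}.
\end{itemize}
This extends the shooting picture of \cite{Appleton} to solutions that need not be $U(2)$-invariant.

\begin{prop}\label{trichotomy}
The three types of solution have the following properties.
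\begin{enumerate}
\item A solution overshoots if and only if $z>0$ somewhere. Such a solution is incomplete.
\item A solution undershoots if and only if $\dot z<0$ somewhere. Such a solution has $z<0$ and $\dot z<0$ for all $r>r_*$, and is complete if and only if it is $U(2)$-invariant.
\item A critical solution is complete, and satisfies $z\to0$ and $\dot z\to0$ as $r\to\infty$. Its functions $f_1,f_2,f_3$ do not all have finite positive limits.
\end{enumerate}
In particular, overshooting and undershooting are open conditions on the parameters in Theorem \ref{shorttime}.
\end{prop}
\begin{proof}
If the solution overshoots, then $\dot z(r_*)>0$, because $z$ and $\dot z$ have no common zero. Just after $r_*$ we have $f_1>f_2\ge f_3$ and $L_1>L_2\ge L_3$. Proposition \ref{runaway} shows that the solution is incomplete and that $\dot z>0$ everywhere.

If the solution undershoots, then \eqref{Flower} shows that $z<0$ and $\dot z<0$ for all $r>r_*$. In the $U(2)$-invariant case it is complete by Lemma \ref{extend}. Otherwise, Proposition \ref{runaway} applies with $i=2$ just after $r_*$, so it is incomplete. Since a critical solution has $z<0$ and $\dot z>0$ everywhere, the first two points follow.

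Now let the solution be critical. We have $2W\xi=\dot z+\dot\psi>0$, so it is complete by Lemma \ref{extend}. Also
\begin{align*}
\int2q(1-q)A_2^2\,dt\le\int F\,dt\le n,
\end{align*}
and $A_2=\max_iA_i$. By Lemma \ref{complete}(c), the increasing function $q$ tends to $1$. If all the $f_i$ had finite positive limits, these would satisfy $f_1=f_2\ge f_3$, and $\rho_2$ would have a positive limit. This is excluded by Lemma \ref{complete}(b).

Finally, suppose that the decreasing function $\dot z$ has a limit $c>0$. Since $d(\dot z^2)/dz=-2F$, estimate \eqref{Flower} gives $\int_{-1}^0|z|A_2^2\,dz<\infty$. On the other hand, \eqref{toda} and the inequality $dt\le dz/c$ give
\begin{align*}
\left|\frac{d}{dz}\log f_i\right|\le C+C\int_{-1}^zA_2^2\,dz\qquad\text{for }z\in(-1,0).
\end{align*}
By Fubini's theorem the right-hand side is integrable on $(-1,0)$. Thus every $\log f_i$ converges, which we have just ruled out.
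\end{proof}

To compare solutions, let $S$ and $\tilde S$ be solutions on $M_n$ and $M_{\tilde n}$, respectively. We write $S\preceq\tilde S$ if
\begin{itemize}
\item $n\ge\tilde n$ and $\kappa\le\tilde\kappa$; and
\item either $S$ is $U(2)$-invariant, or $n=\tilde n=4$ and $\gamma\le\tilde\gamma$.
\end{itemize}
\begin{thm}\label{comparison}
Suppose that $S\preceq\tilde S$.
\begin{enumerate}
\item If $\tilde S\preceq S$ as well, then $S=\tilde S$.
\item If $S\ne\tilde S$, then $S$ overshoots or $\tilde S$ undershoots.
\end{enumerate}
\end{thm}
We prove this theorem in Section \ref{proofcomparison}. Its first part says that Theorem \ref{shorttime} accounts for all $U(2)$-invariant solutions on $M_n$ and for all solutions on $M_4$. Its second part implies that every solution strictly below a critical solution overshoots, and that every solution strictly above one undershoots.

We end this section by showing that undershooting does occur.
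\begin{prop}\label{large}
For each $n$, the solution $S_n(\kappa)$ undershoots when $\kappa$ is sufficiently large. The solution $S(\kappa,\gamma)$ undershoots when $\kappa+\gamma$ is sufficiently large.
\end{prop}
\begin{proof}
We set $\gamma=0$ in the first case. Suppose that the solution does not undershoot, so that $z$ maps $(0,r_*)$ onto $(-\infty,0)$. On this interval $dt\ge dz/n$. Integrating $\ddot m\ge2\kappa^2q$ twice gives $m\ge2\kappa^2q/n^2$.

Next suppose that $n=4$ and $\gamma>0$. We have
\begin{align*}
\ddot y=e^m\big(4(1-q)\sinh y+2q(1-e^{-y})\big)\ge4(1-q)y,
\end{align*}
so $\dot y^2-4(1-q)y^2$ is non-decreasing, and hence non-negative. It follows that $dy/dz\ge(1-q)y/2$, which means that $ye^{q/2}/\sqrt q$ is non-decreasing. By \eqref{initialy}, $y\ge2e^{-1/2}\gamma\sqrt q\ge\gamma\sqrt q$. In all cases, \eqref{Flower} now gives
\begin{align*}
n^2\ge2\int_{-\infty}^0F\,dz\ge4\int_0^1(1-q)\exp\left(\frac{2\kappa^2q}{n^2}+\gamma\sqrt q\right)dq,
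\end{align*}
and this bounds $\kappa$ and $\gamma$.
\end{proof}

\section{$U(2)$-invariant solitons}\label{biaxial}
In this section we show that completeness forces $U(2)$-invariance on $M_1$, $M_2$ and $\mathbb{R}^4$. We also recover the known description of the complete solitons with a four-dimensional symmetry group, since it now takes little extra work.

\subsection{$n=1,2$ and the Eguchi--Hanson metric}
The Eguchi--Hanson metric is the solution $S_2(0)$. It is given by
\begin{align*}
f_2=f_3,\qquad f_2'=\frac{f_1}{2f_2},\qquad q=1-f_2^{-4}.
\end{align*}
Here $q$ is strictly increasing and less than $1$, so $S_2(0)$ is critical.
\begin{prop}\label{n12}
For $n=1,2$, the complete solutions on $M_n$ are exactly the solutions $S_n(\kappa)$ with $\kappa\ge0$.
\end{prop}
\begin{proof}
Every solution $S$ on $M_1$ or $M_2$ satisfies $S_2(0)\preceq S$. If $S\neq S_2(0)$, then $S$ undershoots by Theorem \ref{comparison}. By Proposition \ref{trichotomy}, it is complete if and only if it is $U(2)$-invariant.
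\end{proof}
By uniqueness, $S_1(0)$ is the Taub-Bolt metric.

\subsection{$n\ge3$ and Appleton's solitons}
The next proposition combines Appleton's existence theorem with the uniqueness results of \cite{DW,Law,RT}.
\begin{prop}\label{n3}
For $n\ge3$ there is a number $\kappa_n>0$ such that $S_n(\kappa)$ overshoots for $\kappa<\kappa_n$, is critical for $\kappa=\kappa_n$, and undershoots for $\kappa>\kappa_n$. Thus $S_n(\kappa)$ is complete if and only if $\kappa\ge\kappa_n$. The solution $S_n(\kappa_n)$ is Appleton's non-collapsed soliton.
\end{prop}
\begin{proof}
Since $S_n(0)\preceq S_2(0)$, the solution $S_n(0)$ overshoots. For large $\kappa$, the solution $S_n(\kappa)$ undershoots. Both conditions are open, so $S_n(\kappa_n)$ is critical for some $\kappa_n>0$. Theorem \ref{comparison} determines the type of every other $S_n(\kappa)$. Appleton's soliton is complete and has $f_1\sim f_2=f_3\sim C\sqrt r$ \cite{Appleton}, so it is critical by Proposition \ref{trichotomy}.
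\end{proof}

\subsection{Solitons on $\mathbb{R}^4$ and $\mathbb{S}^2\times\mathbb{R}^2$}
We use a standard fact about singular initial value problems (see \cite[Theorem 4.7]{FH}). If $G$ is smooth, $G(0,0)=0$, and no eigenvalue of $\partial_\eta G(0,0)$ is a positive integer, then $r\eta'=G(r,\eta)$ has a unique smooth solution near $r=0$ with $\eta(0)=0$.

We will apply this to the system consisting of \eqref{conservation} and the three equations $L_i'+\xi L_i=\rho_i$. The remaining equation of \eqref{ode} is then automatic. Indeed, it is equivalent to the vanishing of $E=\xi^2-\sum L_i^2-\sum\rho_i-\kappa^2$. The identity $(\sum\rho_i)'=-2\sum\rho_iL_i$ gives $(W^2E)'=0$, and $W^2E\to0$ at a smooth singular orbit.

\begin{prop}\label{nut}
Every complete solution on $\mathbb{R}^4$ satisfies $f_1\le f_2=f_3$, after relabelling. These solutions are in bijection with the pairs $(\kappa^2,\nu)\in[0,\infty)^2$, where $\nu=\lim_{r\to0}r^{-2}\log(f_2/f_1)$.
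\end{prop}
\begin{proof}
By Lemma \ref{sign}, the $f_i$ are ordered near $r=0$, and the $L_i$ are ordered in the same way. If the solution is complete, Proposition \ref{runaway} shows that the two largest $f_i$ coincide, so we may assume that $f_1\le f_2\equiv f_3$ near $r=0$. For any solution with this property, either $z\equiv0$, or $z$ and $\dot z$ are negative near $r=0$. In the second case they stay negative by \eqref{Flower}. Hence $f_1\le f_2$ everywhere, and the solution is complete by Lemma \ref{extend}.

It remains to parametrise the solutions with $f_2=f_3$. Write $f_i=\frac r2e^{h_i}$, $w=rv$ and $D=r\,d/dr$. Up to terms that are at least quadratic in $(h,Dh,w)$, the equations are
\begin{align*}
(D+4)(D-2)h_i+(D+4)(h_1+h_2+h_3)+w=0,\qquad (D+2)w=\kappa^2r^2 .
\end{align*}
The indicial roots are $2$ and $-4$ for $h_2-h_1$, $-1$ and $-4$ for $\sum h_i$, and $-2$ for $w$. The value of $r^{-2}(h,Dh,w)$ at $r=0$ is determined by $\kappa^2$ and $\nu$. Let $\eta$ be the difference between $r^{-2}(h,Dh,w)$ and this value. The eigenvalues in the equation for $\eta$ are the indicial roots minus $2$, so none is positive. We obtain a unique smooth solution for each $(\kappa^2,\nu)$. It is even in $r$ by uniqueness, so the metric is smooth. Finally, $f_1\le f_2$ near $r=0$ exactly when $\nu\ge0$, since $\nu=0$ gives $f_1\equiv f_2$ by uniqueness.
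\end{proof}
Rescaling multiplies $\kappa^2$ and $\nu$ by the same factor. Up to scaling we therefore have the flat metric $(0,0)$, and an arc which runs from the Taub-NUT metric ($\kappa=0$) to the Bryant soliton ($\nu=0$); cf.\ \cite[Section 8]{Appleton}.

An $SO(3)\times SO(2)$-invariant metric on $\mathbb{S}^2\times\mathbb{R}^2$ has the form $dr^2+f_1^2d\theta^2+f_2^2g_{\mathbb{S}^2}$, and we scale so that $f_2(0)=1$. The soliton equations are again \eqref{ode} and \eqref{conservation}, now with $f_3=f_2$, $\rho_1=0$ and $\rho_2=\rho_3=f_2^{-2}$.
\begin{prop}\label{product}
For each $\kappa\ge0$ there is exactly one such soliton, and it is complete.
\end{prop}
\begin{proof}
Write $f_1=re^{h_1}$, $f_2=e^{h_2}$ and $w=rv$. Up to terms that are at least quadratic in $(r,h,Dh,w)$, the equations are
\begin{align*}
D(D+1)h_1+2Dh_2+w=0,\qquad D^2h_2=0,\qquad Dw=0.
\end{align*}
There are no positive indicial roots, so there is a unique smooth solution, and it is even. Since $(W\xi)'=W(2f_2^{-2}+\kappa^2)>0$, the proof of Lemma \ref{extend} gives completeness.
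\end{proof}
This family consists of the Schwarzschild metric ($\kappa=0$) and the doubly warped solitons considered by Ivey \cite{Ivey}.

\section{$SU(2)$-invariant solitons for $n=4$}
We now turn to the solutions $S(\kappa,\gamma)$ with $\gamma>0$, which are all the solutions on $M_4$ that are not $U(2)$-invariant.

\subsection{Existence and uniqueness}
\begin{thm}\label{curve}
There is a strictly decreasing homeomorphism $\Gamma:[0,\kappa_4]\to[0,\frac12]$ such that, for $\gamma>0$, the solution $S(\kappa,\gamma)$ is complete if and only if $\kappa<\kappa_4$ and $\gamma=\Gamma(\kappa)$. The solution $S(0,\frac12)$ is the Atiyah--Hitchin metric.
\end{thm}
\begin{proof}
By Proposition \ref{trichotomy}, a solution with $\gamma>0$ is complete if and only if it is critical. If $\kappa\ge\kappa_4$ and $\gamma>0$, then $S(\kappa,\gamma)$ lies strictly above the critical solution $S_4(\kappa_4)$, so it undershoots.

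Fix $\kappa\in[0,\kappa_4)$. Then $S(\kappa,0)$ overshoots by Proposition \ref{n3}, and $S(\kappa,\gamma)$ undershoots for large $\gamma$ by Proposition \ref{large}. These conditions are open and mutually exclusive, so there is a $\gamma>0$ for which $S(\kappa,\gamma)$ is critical. By Theorem \ref{comparison}, two distinct critical solutions are never comparable. Hence this value $\gamma=\Gamma(\kappa)$ is unique, and $\Gamma$ is strictly decreasing.

Put $\Gamma(\kappa_4)=0$. The graph of $\Gamma$ is then the set of all critical parameters in $[0,\infty)^2$. This set is closed by Proposition \ref{trichotomy} and bounded by Proposition \ref{large}. A function with compact graph is continuous, so $\Gamma$ is a homeomorphism onto $[0,\Gamma(0)]$.

The Atiyah--Hitchin metric \cite{AH}, on the double cover of the moduli space of centred two-monopoles, is a complete $SU(2)$-invariant Ricci-flat metric on $M_4$. In our notation it satisfies
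\begin{align*}
2f_2f_3f_1'=(f_2+f_3)^2-f_1^2,\qquad 2f_1f_3f_2'=(f_1+f_3)^2-f_2^2,\qquad 2f_1f_2f_3'=(f_1-f_2)^2-f_3^2 .
\end{align*}
The terms of order $r$ in the second equation give $4\gamma=4-4\gamma$. Thus this metric is $S(0,\frac12)$, and $\Gamma(0)=\frac12$.
\end{proof}
We define $g_\kappa$ to be the metric of $S(\kappa,\Gamma(\kappa))$.

\begin{proof}[Proof of Theorem \ref{main}]
The statements about $M_4$ follow from Theorems \ref{shorttime} and \ref{curve} and Proposition \ref{n3}, once we know that the $g_\kappa$ are pairwise non-homothetic. Only $g_0$ is Ricci-flat. For $\kappa>0$ we have $v>0$ when $r>0$, so the bolt is the set where $\scal=\kappa^2-v^2$ attains its maximum. Hence $\kappa$ is a homothety invariant of $g_\kappa$.

The last statement follows from Propositions \ref{n12} and \ref{nut} for $M_1$, $M_2$ and $\mathbb{R}^4$, and from \eqref{smooth} for $n\notin\{1,2,4\}$.
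\end{proof}
\begin{rmk}
For $0<\kappa<\kappa_4$, the full isometry group of $g_\kappa$ is three-dimensional. Indeed, every isometry preserves the bolt, and hence each orbit. The principal curvatures $L_1>L_2>L_3$ of a principal orbit are distinct, so its points have finite stabilisers.
\end{rmk}

\begin{proof}[Proof of Theorem \ref{classification}]
By \cite[Section 2]{Donovan}, after passing to a subgroup and a finite cover of the group, the action is that of $SU(2)$ on $\mathbb{S}^3\times\mathbb{R}$, $\mathbb{R}^4$ or $M_n$, or that of $SO(3)\times SO(2)$ on $\mathbb{S}^2\times\mathbb{R}^2$. A complete steady gradient soliton with two ends is the product of a line and a compact Ricci-flat manifold \cite[Theorem 4.2]{MW}. A compact Ricci-flat three-manifold is flat and not simply connected, so $\mathbb{S}^3\times\mathbb{R}$ does not occur. The other cases are covered by Theorem \ref{main} and Propositions \ref{n12}--\ref{product}. The Ricci-flat metrics are those with $\kappa=0$, and each has been identified above.
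\end{proof}

\subsection{Asymptotics}
\begin{prop}\label{asymptotics}
For each $\kappa\in[0,\kappa_4)$, the metric $g_\kappa$ has $f_1/f_2\to1$ and $f_3\to\ell(\kappa)\in(0,\infty)$ as $r\to\infty$. If $\kappa>0$, then $f_1^2\sim f_2^2\sim2r/\kappa$. The function $\ell$ is continuous on $[0,\kappa_4)$, and tends to infinity as $\kappa\to\kappa_4$.
\end{prop}
\begin{proof}
We already know that $f_1/f_2\to1$. Fix $\kappa_0\in[0,\kappa_4]$, and choose $r_0$ so that $q(r_0)>\frac12$ for all $\kappa$ near $\kappa_0$. We work on $[r_0,\infty)$, and $c,C$ denote positive constants which are uniform for these values of $\kappa$. By \eqref{Flower},
\begin{align}\label{Ftail}
F\ge(1-q)e^{m+y},\qquad\text{while}\qquad\int F\,dt\le4 .
\end{align}
Since $\ddot m\ge e^m$ and $\dot m>0$, the function $\dot m^2-2e^m$ is non-decreasing, so $\dot m\ge ce^{m/2}$. By \eqref{toda} and \eqref{Ftail},
\begin{align}\label{f3}
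-F\le\frac{d^2}{dt^2}\log f_3\le\frac12e^{m-y}.
\end{align}
The lower bound gives $\frac{d}{dt}\log f_3\ge-C$. Consequently
\begin{align}\label{lowerf3}
\log f_3-Ce^{-m/2}\quad\text{is non-decreasing.}
\end{align}

Now assume that $\kappa_0<\kappa_4$, so that $y,\dot y\ge c$. From \eqref{forces} and \eqref{Ftail} we have $ce^m\le\ddot y\le2F+2e^m$. Integrating the upper bound, and using $dt\le Ce^{-m/2}dm$, gives $\dot y\le Ce^{m/2}$. Therefore $\ddot y\ge c\dot y^2$. For a small uniform $\epsilon\in(0,1)$, it follows that
\begin{align*}
\frac{d}{dt}\big(e^{-\epsilon y}\dot y\big)=e^{-\epsilon y}(\ddot y-\epsilon\dot y^2)\ge\frac12e^{-\epsilon y}\ddot y\ge ce^{m-y}.
\end{align*}
Comparing with \eqref{f3}, we find that $\frac{d}{dt}\log f_3\le Ce^{-\epsilon y}\dot y$. Consequently
\begin{align}\label{upperf3}
\log f_3+Ce^{-\epsilon y}\quad\text{is non-increasing.}
\end{align}
Since $y$ is monotone, \eqref{lowerf3} and \eqref{upperf3} show that $f_3$ has a finite positive limit $\ell(\kappa)$. The last part of Proposition \ref{trichotomy} then forces $y\to\infty$, so $f_2\to\infty$ and $m\to\infty$. We obtain
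\begin{align*}
-Ce^{-m(r)/2}\le\log\ell(\kappa)-\log f_3(r)\le Ce^{-\epsilon y(r)}\qquad\text{for }r\ge r_0.
\end{align*}
Taking $r$ large and then $\kappa$ close to $\kappa_0$ proves that $\ell$ is continuous. If instead $\kappa_0=\kappa_4$, then \eqref{lowerf3} still gives $\ell(\kappa)\ge cf_3(r)$ for all $r\ge r_0$. As $f_3$ is unbounded on Appleton's soliton, $\ell(\kappa)\to\infty$ when $\kappa\to\kappa_4$.

Finally, let $0<\kappa<\kappa_4$. We have $R_1,R_2\to1/\ell$ and $R_3\to0$, so every $\rho_i$ tends to $0$. The function $\xi$ decreases to a limit $\xi_\infty\ge\kappa>0$. Equations \eqref{ode} and \eqref{conservation} give $L_i\to0$ and $v\to\kappa^2/\xi_\infty$, whence $\xi_\infty=\kappa$. The function $P=f_1f_2$ satisfies
\begin{align*}
P''+(\xi-L_1-L_2)P'=P(\rho_1+\rho_2)=\frac{f_1^2+f_2^2-f_3^2}{f_1f_2}\longrightarrow2,
\end{align*}
so $P'\to2/\kappa$, as required.
\end{proof}
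\begin{rmk}
For $\kappa>0$, the soliton $g_\kappa$ has quadratic volume growth. The rescaled metric $\kappa^2g_\kappa$ satisfies $\scal+|\nabla u|^2=1$, and its function $f_3$ converges to $\kappa\ell(\kappa)$. By Proposition \ref{asymptotics}, this limit takes every value in $(0,\infty)$. We do not know whether it is monotone in $\kappa$.
\end{rmk}

\section{The comparison principle}\label{proofcomparison}
It remains to prove Theorem \ref{comparison}. On $(0,r_*)$ we use $z$ as the independent variable; it ranges over an interval $(-\infty,z_*)$ with $z_*\le0$. Put $T=1/\dot z$ and
\begin{align*}
X=(T,m,y,\psi,\dot m,\dot y,\dot\psi)\in\Omega=(0,\infty)\times[0,\infty)^6 .
\end{align*}
Then \eqref{system} becomes
\begin{align}\label{cooperative}
\frac{dX}{dz}=G(z,X;\kappa)=\big(T^3F,\ T\dot m,\ T\dot y,\ T\dot\psi,\ T\Phi_1,\ T\Phi_2,\ T\Phi_3\big).
\end{align}
For $z<0$ and $X\in\Omega$, every component of $G$ is non-decreasing in $\kappa$ and in every component of $X$. Such systems preserve the componentwise order, by the classical theorem of Kamke and M\"uller (see \cite[Chapter 3]{Smith}). Some care is needed here because the initial conditions are imposed at $z=-\infty$.

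\begin{lem}\label{order}
If $S\preceq\tilde S$, then $X\le\tilde X$ componentwise on $(-\infty,\min\{z_*,\tilde z_*\})$.
\end{lem}
\begin{proof}
Let $N=\max\{X-\tilde X,0\}$, taken componentwise. We label its components $N_T,N_m,\dots,N_{\dot\psi}$, and write $|N|$ for their sum. The function $N$ is locally Lipschitz, and $X-N=\min\{X,\tilde X\}$ lies in $\Omega$. Monotonicity gives $G(z,\tilde X;\tilde\kappa)\ge G(z,X-N;\kappa)$ and $G(z,X;\kappa)\ge G(z,X-N;\kappa)$. Hence, almost everywhere,
\begin{align}\label{Ninequality}
\frac{dN}{dz}\le G(z,X;\kappa)-G(z,X-N;\kappa).
\end{align}
By Gr\"onwall's inequality, it suffices to show that $N$ vanishes for all sufficiently negative $z$.

Put $s=\sqrt q=e^{z/2}$. By \eqref{initial} and the inequality $1/n\le1/\tilde n$, we have $|N|=O(s)$ as $z\to-\infty$. Thus
\begin{align*}
\sigma(z)=\sup_{(-\infty,z]}\frac{|N|}{s}
\end{align*}
is finite and non-decreasing. On the segment from $X-N$ to $X$, the first component is bounded and the other six are $O(s)$. By \eqref{forces}, the functions $F,\Phi_1,\Phi_2,\Phi_3$ and their derivatives with respect to $m$ and $\psi$ are $O(s)$ on this segment. Their derivatives with respect to $y$ are bounded, and $\partial\Phi_2/\partial y=4+O(s)$. For very negative $z$, \eqref{Ninequality} therefore gives
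\begin{align}\label{others}
\frac{d}{dz}\big(N_T+N_{\dot m}+N_{\dot\psi}\big)\le CN_y+Cs|N|,\qquad \frac{d}{dz}\big(N_m+N_\psi\big)\le C\big(N_{\dot m}+N_{\dot\psi}\big)+Cs|N| .
\end{align}

We claim that $B=2N_y+N_{\dot y}$ satisfies $B\le Cs^2\sigma$. If $S$ is $U(2)$-invariant, then $B=0$. Otherwise $n=\tilde n=4$, so the first component on the segment is $\frac14+O(s)$, and
\begin{align*}
\frac{dN_y}{dz}\le\frac14N_{\dot y}+Cs|N|,\qquad \frac{dN_{\dot y}}{dz}\le N_y+Cs|N| .
\end{align*}
It follows that $dB/dz\le B/2+Cs|N|$, or equivalently, $d(B/s)/dz\le C|N|$. Since $\gamma\le\tilde\gamma$, \eqref{initialy} shows that $B/s\to0$ as $z\to-\infty$. Integration proves the claim.

We now integrate the two inequalities of \eqref{others} in turn from $-\infty$, and obtain $|N|\le Cs^2\sigma$. Hence $\sigma\le Cs\sigma$, so $\sigma=0$ as soon as $Cs<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comparison}]
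If $S\preceq\tilde S$ and $\tilde S\preceq S$, then $X=\tilde X$ near $z=-\infty$ by Lemma \ref{order}. The functions $f_i$ and $u$ are determined by $(z,m,y,\psi)$, and $r=\int_{-\infty}^zWT\,dz$. Thus $S$ and $\tilde S$ agree near $r=0$, and hence everywhere. This proves the first point.

For the second point, suppose that $S\preceq\tilde S$, that $S\ne\tilde S$, and that $\tilde S$ does not undershoot. Then $\tilde z_*=0$ by Proposition \ref{trichotomy}. On $(-\infty,z_*)$ consider
\begin{align*}
Q(z)=\frac1{T^2}-\frac1{\tilde T^2}=n^2-\tilde n^2+2\int_{-\infty}^z(\tilde F-F)\,dz .
\end{align*}
By Lemma \ref{order}, $Q$ is non-negative and non-decreasing.

We claim that $Q$ does not vanish identically. If it did, we would have $n=\tilde n$, $T=\tilde T$ and $F=\tilde F$. Since $F$ is strictly increasing in both $m$ and $y$, Lemma \ref{order} would give $m=\tilde m$ and $y=\tilde y$. The equation for $\ddot m$ would then yield $\kappa^2e^\psi=\tilde\kappa^2e^{\tilde\psi}$, and so $\kappa=\tilde\kappa$ on letting $z\to-\infty$. Together with $y=\tilde y$, this would imply $\tilde S\preceq S$, and hence $S=\tilde S$.

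Therefore $\dot z^2\ge Q$ has a positive lower bound as $z\to z_*$. If $S$ undershot or were critical, we would have $\dot z\to0$ as $z\to z_*$, by definition in the first case and by Proposition \ref{trichotomy} in the second. We conclude that $S$ overshoots.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Appleton}
A. Appleton, \textit{A family of non-collapsed steady Ricci solitons in even dimensions greater or equal to four}, arXiv:1708.00161.

\bibitem{AH}
M. Atiyah and N. Hitchin, \textit{The geometry and dynamics of magnetic monopoles}, Princeton University Press, 1988.

\bibitem{Buttsworth}
T. Buttsworth, \textit{$SU(2)$-invariant steady gradient Ricci solitons on four-manifolds}, arXiv:2111.12807.

\bibitem{BDW}
M. Buzano, A. Dancer and M. Wang, \textit{A family of steady Ricci solitons and Ricci-flat metrics}, Comm. Anal. Geom. \textbf{23} (2015), no. 3, 611--638.

\bibitem{Chen}
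B.-L. Chen, \textit{Strong uniqueness of the Ricci flow}, J. Differential Geom. \textbf{82} (2009), no. 2, 363--382.

\bibitem{DW}
Y. Deng and G. Wang, \textit{Classification of cohomogeneity one steady gradient Ricci solitons in dimensions four and five}, arXiv:2611.08206.

\bibitem{DWshrinking}
Y. Deng and G. Wang, \textit{Classification of four dimensional cohomogeneity one shrinking gradient Ricci solitons}, arXiv:2612.32896.

\bibitem{Donovan}
P. Donovan, \textit{Cohomogeneity one 4-dimensional gradient Ricci solitons}, arXiv:2503.15033.

\bibitem{FH}
L. Foscolo and M. Haskins, \textit{New $G_2$-holonomy cones and exotic nearly K\"ahler structures on $S^6$ and $S^3\times S^3$}, Ann. of Math. \textbf{185} (2017), no. 1, 59--130.

\bibitem{Ivey}
T. Ivey, \textit{New examples of complete Ricci solitons}, Proc. Amer. Math. Soc. \textbf{122} (1994), no. 1, 241--245.

\bibitem{Law}
M. B. Law, \textit{Uniqueness and stability of Appleton's solitons}, arXiv:2611.10444.

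\bibitem{MW}
O. Munteanu and J. Wang, \textit{Smooth metric measure spaces with non-negative curvature}, Comm. Anal. Geom. \textbf{19} (2011), no. 3, 451--486.

\bibitem{RT}
E. Ribeiro Jr and H. Tran, \textit{Steady conformally K\"ahler Ricci solitons with isoparametric potential}, arXiv:2610.40994.

\bibitem{Smith}
H. L. Smith, \textit{Monotone dynamical systems}, Mathematical Surveys and Monographs 41, American Mathematical Society, 1995.

\bibitem{Stolarski}
M. Stolarski, \textit{Steady Ricci solitons on complex line bundles}, arXiv:1511.04087.

\bibitem{VZ}
L. Verdiani and W. Ziller, \textit{Smoothness conditions in cohomogeneity one manifolds}, Transform. Groups (2020), doi: 10.1007/s00031-020-09618-9.

\bibitem{Wink}
M. Wink, \textit{Cohomogeneity one Ricci solitons from Hopf fibrations}, arXiv:1706.09712.

\end{thebibliography}
\end{document}
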